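\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Uniform bounds and failure of eventual periodicity\\ for the KdV equation posed on the half line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the large-time behavior of the wave maker problem
\[
\begin{cases}
u_t+\beta u_x+uu_x+u_{xxx}=0,\\
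u(x,0)=0,\quad u(0,t)=h(t),
\end{cases}\qquad x,t>0,
\]
with $\beta\ge0$ and no damping. Every bounded Lipschitz signal $h$ with $h(0)=0$, of any size, is shown to produce a solution that is bounded on the whole quarter plane:
$|u|\le C(\beta+\|h\|_\infty+\|h'\|_\infty^{2/5})$.
For $\beta>0$ the linearized problem has no such bound. We then disprove the general conjecture that periodic forcing produces an eventually periodic solution. The conjecture fails for $h=A\sin\omega t$ whenever $(12+\theta)\beta\omega^{2/3}\le A^2\le c(\theta)\omega^{4/3}$ with $A,\theta>0$. For $\beta=0$ this includes all sufficiently small amplitudes. Both results rest on a sign property of the time part of the Lax pair that does not involve the unknown boundary values.
\end{abstract}

\tableofcontents

\section{Introduction}

The initial-boundary-value problem (IBVP)
\begin{equation}\label{kdv}
\begin{cases}
u_t+\beta u_x+uu_x+u_{xxx}=0,\\
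u(x,0)=0,\quad u(0,t)=h(t),
\end{cases}\qquad x,t>0,
\end{equation}
where $\beta\ge0$, models long waves sent by a wave maker into a channel at rest. Up to a constant factor in $u$, it is the right-going equation in the KdV-KdV system of Li, Chen, Yang and Zhang \cite{LCYZ}, with the coupling removed. Its well-posedness is well understood \cite{BSZ02,BSZ06,CK,Fam,Hol,Cav}, and \cite{LCYZ} extends the local theory to the system. The estimates in these works hold on bounded time intervals. When the wave maker never stops, two basic questions remain. Do the waves stay bounded? Does periodic forcing lead to periodic motion at each point of the channel?

We first recall the earlier work. The wave maker can supply an unlimited amount of energy, so the conservation laws do not answer the first question. Bona and Wu \cite{BW} obtained bounds on the energy that grow algebraically in time. The second question comes from the experiments of Bona, Pritchard and Scott \cite{BPS}, where such eventual periodicity was observed. For small forcing it was proved by Bona, Sun and Zhang \cite{BSZ03} with a damping term added, and by Usman and Zhang \cite{UZ} on a bounded interval. It also holds for the linearization of \eqref{kdv} \cite{SWY,BW,MMH}. For the nonlinear problem, the expectation that it holds is supported by the computations of Shen, Wu and Yuan \cite{SWY}. It is also supported by Bona and Lenells \cite{BL}, who showed that for sinusoidal forcing and $\beta=1$ the traces $u_x(0,t)$ and $u_{xx}(0,t)$ are asymptotically periodic to second order in perturbation theory. On the other hand, numerics and formal modulation theory predict that a sufficiently high constant boundary value emits an endless train of waves \cite{CXB,MS}. We answer the first question positively for all amplitudes, and the second negatively.

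\begin{defi}[Admissible signals]
A function $h:[0,\infty)\to\R$ is admissible if it is bounded and Lipschitz and $h(0)=0$. An admissible $h$ is called smooth if it is $C^\infty$ and vanishes near $t=0$. We write
\[
M:=\beta+\|h\|_\infty+\|h'\|_\infty^{2/5}.
\]
\end{defi}

We use the following facts from \cite{BSZ02,Fam}. For admissible $h$, the IBVP \eqref{kdv} has a global solution $u\in C([0,\infty);H^1(\R^+))$. On bounded time intervals it depends continuously on $h\in H^1_{loc}$. If $h$ is smooth, then $u\in C([0,\infty);H^s(\R^+))$ for every $s$.

\begin{thm}[Uniform bounds]\label{T-bound}
There is an absolute constant $C$ such that, for every $\beta\ge0$ and every admissible $h$,
\[
\sup_{x,t\ge0}|u(x,t)|\le CM .
\]
Moreover, the traces $u_x(0,\cdot)$ and $u_{xx}(0,\cdot)$ are uniformly H\"older continuous, and
\[
|u_x(0,t)|\le CM^{3/2},\qquad |u_{xx}(0,t)|\le CM^2 .
\]
\end{thm}

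This is a nonlinear effect. If $\beta>0$ and the term $uu_x$ is dropped, some admissible signals produce unbounded solutions (Remark \ref{R-lin}).

\begin{defi}[Eventual periodicity]
A function $f$ of $t$ is eventually $T$-periodic if $f(t+T)-f(t)\to0$ as $t\to\infty$. The solution $u$ is eventually $T$-periodic if $u(x,\cdot)$ has this property for every $x>0$.
\end{defi}

This is weaker than convergence to a time-periodic solution. Even so, it can fail.

\begin{thm}[Failure of eventual periodicity]\label{T-sine}
For every $\theta>0$ there is $c(\theta)>0$ with the following property. Let $h(t)=A\sin\omega t$, where $A,\omega>0$ and
\[
(12+\theta)\,\beta\,\omega^{2/3}\le A^2\le c(\theta)\,\omega^{4/3}.
\]
Then the solution of \eqref{kdv} is not eventually $2\pi/\omega$-periodic, and neither is the pair $(u_x(0,\cdot),u_{xx}(0,\cdot))$.
\end{thm}

For $\beta=1$ the theorem applies to $h=4\omega^{1/3}\sin\omega t$ for all large $\omega$. For $\beta=0$ it applies at every frequency and every sufficiently small amplitude.

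For $s>0$, the function $s^2u(sx,s^3t)$ solves \eqref{kdv} after the replacements
\begin{equation}\label{scale}
\beta\mapsto s^2\beta,\qquad h\mapsto s^2h(s^3\,\cdot),\qquad M\mapsto s^2M .
\end{equation}
So the period may be taken to be $2\pi$, and Theorem \ref{T-sine} follows from the next result, which allows any wave form and any transient.

\begin{thm}\label{T-gen}
For every $\theta>0$ there is $\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$. Let $h$ be admissible with $\max\{\beta,\|h\|_\infty,\|h'\|_\infty\}\le\eps$. Suppose that $h(t)-h_{per}(t)\to0$ as $t\to\infty$, where $h_{per}=\sum_nh_ne^{int}$, and that
\begin{equation}\label{super}
h_*:=h_0+\frac16\sum_{n\ne0}|n|^{-2/3}|h_n|^2\ \ge\ (1+\theta)\beta+\theta\eps^2 .
\end{equation}
Then the pair $(u_x(0,\cdot),u_{xx}(0,\cdot))$ is not eventually $2\pi$-periodic. Furthermore, every interval $(0,\delta)$ contains a set of positive measure of points $x$ at which $u(x,\cdot)$ is not eventually $2\pi$-periodic.
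\end{thm}

Condition \eqref{super} has a simple heuristic meaning. The oscillating boundary layer raises the mean level next to it to about $h_*$. A step of this height turns into an undular bore whose trailing edge has velocity $\beta-h_*$ \cite{GP}. If $h_*>\beta$, the bore cannot leave the wave maker, and it oscillates there at a frequency of its own.

We do not prove that eventual periodicity holds below this threshold. In particular, Theorem \ref{T-sine} says nothing about the limit $A\to0$ with $\beta>0$ and $\omega$ fixed. The proofs use the Lax pair of the scalar equation and do not cover the coupled system of \cite{LCYZ}.

\section{Outline of the method and applications}

\subsection{Key ingredients in the proofs}

Set
\[
q=-\frac{\beta+u}6,\qquad \lam_0=-\frac\beta6,\qquad g_j(t)=\partial_x^jq(0,t),\qquad p=2g_0+4\lam ,
\]
so that $q_t=6qq_x-q_{xxx}$. The trace $g_0$ is prescribed, while $g_1$ and $g_2$ are unknown. At $x=0$ the time part of the Lax pair is
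\begin{equation}\label{lax}
\psi_t=p\phi-g_1\psi,\qquad \phi_t=\big((g_0-\lam)p-g_2\big)\psi+g_1\phi .
\end{equation}
Let $m(t,\lam)=\phi/\psi$ for the solution with initial value $(1,i\sqrt{\lam-\lam_0})$. Square roots are principal, and on the negative axis they are limits from above. Then
\begin{equation}\label{ric}
m_t=(g_0-\lam)p-g_2+2g_1m-pm^2 .
\end{equation}
On $\C_+=\{\im\lam>0\}$, $m(t,\cdot)$ is the Weyl function of $-\partial_x^2+q(\cdot,t)$ on $\R^+$. This evolution of the Weyl function is well known; see \cite{Sak}, and compare the global relation of Fokas \cite{Fok}. The difficulty in using it is the presence of $g_1$ and $g_2$. Our starting point is that both cancel in the identity
\begin{equation}\label{J}
\frac d{dt}\im(\bar\psi\phi)=-(\im\lam)\,J,\qquad J:=4|\phi|^2+(8\re\lam-2g_0)|\psi|^2 ,
\end{equation}
which holds for every solution of \eqref{lax}.

\begin{pro}\label{P-pos}
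Let $h$ be smooth and let $L\ge\sup_t|g_0(t)|$. For every $t\ge0$, $m(t,\cdot)$ is a holomorphic map from $\D_L:=\C_+\cup\{\re\lam>L\}$ into $\C_+$.
\end{pro}

The Schwarz--Pick lemma then controls $m$ near $(L,\infty)$, independently of $t$. Define
\[
k=\sqrt{\lam-g_0},\qquad \nu=m-ik,\qquad r=\frac{m-ik}{m+ik},\qquad z=-2i\sqrt\lam ,
\]
and let $\Omega_R=\{|z|\ge R,\ -\frac{2\pi}3\le\arg z\le0\}$. This sector corresponds to $-\frac\pi3\le\arg\lam\le\pi$. We extend $h$ and $u$ by zero to $t<0$, so that $\nu=0$ there. A Lyapunov functional gives the following estimate.

\begin{pro}\label{P-diss}
If $h$ is smooth and $M\le1$, then for every $t_1$,
\[
\int_{t_1-1}^{t_1}\int_4^\infty\lam|r|^2\,d\lam\,dt\le C .
\]
\end{pro}

The next proposition provides compactness.

\begin{pro}\label{P-reg}
There are absolute constants $R\ge4$ and $C$ with the following property. If $h$ is smooth, $M\le1$, and $|g_1|,|g_2|\le1$ on $(-\infty,t_1]$, then
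\[
|\nu|\le C|z|^{-2}\quad\text{on }(-\infty,t_1]\times\Omega_R,\qquad \|(g_1,g_2)\|_{C^{1/6}[t_1-1,t_1]}\le C .
\]
\end{pro}

These two propositions and a rescaling argument bound $g_1$ and $g_2$. A trace formula then carries the bound from $x=0$ to all $x>0$.

Theorem \ref{T-gen} is proved by contradiction. If the traces are eventually periodic, then their limits as $t\to\infty$ make \eqref{lax} a periodic system, and we can determine the form of its Floquet exponent. Under \eqref{super}, the rotation number of this system strictly decreases on an interval below $\lam_0$. This is incompatible with the monotonicity of a Weyl function below the essential spectrum.

Several ideas are borrowed. Deift, Kriecherbauer and Venakides \cite{DKV} studied the flux of eigenvalues created by boundary forcing in the Toda lattice. The link between rotation numbers and Weyl functions is due to Johnson and Moser \cite{JM}. The first step in the proof of Proposition \ref{P-floq} is an elementary analogue, in the time variable, of Remling's theorem \cite{Rem} on limits of potentials with absolutely continuous spectrum.

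\subsection{Application to particular signals}

\begin{proof}[\bf Proof of Theorem \ref{T-sine}]
By \eqref{scale} we may take $\omega=1$. Then $h_*=A^2/12$. Choose $\theta'>0$ with $\frac{1+\theta'}{12+\theta}+\theta'\le\frac1{12}$. If $c(\theta)$ is small, Theorem \ref{T-gen} applies with $\eps=A$ and with $\theta'$ in place of $\theta$.
\end{proof}

For $\beta=0$, the same argument applies to all small nonzero multiples of any nonzero periodic admissible signal with mean zero. We also obtain the persistent oscillation predicted in \cite{CXB,MS}, without any smallness assumption.

\begin{cor}
Let $h$ be admissible and suppose that $h(t)\to h_\infty>\beta$. Then there is $T_0>0$ such that $u$ is not eventually $T$-periodic for any $T\in(0,T_0]$. In particular, $u(\cdot,t)$ has no pointwise limit as $t\to\infty$.
\end{cor}

\begin{proof}
Fix $\theta>0$ with $h_\infty>(1+\theta)\beta$, and apply \eqref{scale} with $s^3=T/2\pi\le1$. Then $h_*=s^2h_\infty$, and we may take $\eps=s^2(\beta+\|h\|_\infty+\|h'\|_\infty)$. For small $s$, both $\eps\le\eps_0$ and \eqref{super} hold.
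\end{proof}

\begin{rem}\label{R-lin}\rm
Let $\beta=1$ and drop $uu_x$ from \eqref{kdv}. The map $h\mapsto u(x,\cdot)$ is then a Fourier multiplier in $t$; see \cite{BSZ02} or \cite[Section 4.1]{LCYZ}. For $|\tau|<\frac2{3\sqrt3}$ its symbol is $e^{-i\xi(\tau)x}$, where $\xi-\xi^3=\tau$ and $|\xi|<\frac1{\sqrt3}$. Take a nonzero bump function $\chi$ supported where $\xi''\ne0$, and let $K_x$ be the kernel of the multiplier $\chi e^{-i\xi x}$.

If every admissible $h$ gave a bounded solution, the uniform boundedness principle and invariance under time translations would give $\sup_x\|K_x\|_{L^1}<\infty$. But $\|K_x\|_{L^2}$ does not depend on $x$, and $\|K_x\|_{L^\infty}\ls x^{-1/2}$ by van der Corput's lemma. Hence $\|K_x\|_{L^1}\gtrsim x^{1/2}$, a contradiction.
\end{rem}

\subsection{Outline of the remaining sections}
\begin{itemize}
\item Section \ref{S-pre} collects the spectral tools and proves Proposition \ref{P-pos}.
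\item Section \ref{S-bd} proves Propositions \ref{P-diss} and \ref{P-reg} and Theorem \ref{T-bound}.
\item Section \ref{S-lim} describes the possible periodic limits of the boundary values.
\item Section \ref{S-fail} proves Theorem \ref{T-gen}.
\end{itemize}

\section{Preliminaries}\label{S-pre}

We write $X\ls Y$ or $X=O(Y)$ for $|X|\le CY$. Unless stated otherwise, $C$ is absolute in Sections \ref{S-pre} and \ref{S-bd}, and may depend on $\theta$ afterwards.

\begin{lem}\label{L-jost}
Let $h$ be smooth. On $\C_+$, $m(t,\cdot)$ is the Weyl function of $-\partial_x^2+q(\cdot,t)$ on $\R^+$. As $\lam\to+\infty$,
\begin{equation}\label{asym}
\nu=\frac{g_1}{4\lam}+\frac{ig_2}{8\lam^{3/2}}+O(\lam^{-2}),
\end{equation}
with a constant that depends on $h$ and is locally bounded in $t$.
\end{lem}

\begin{proof}
Multiply \eqref{kdv} by $u$ times a bounded increasing approximation of $e^x$, as in \cite{Kato}. Gronwall's inequality bounds $\int_0^\infty e^xu^2dx$ locally in $t$. By interpolation, all derivatives of $u$ decay exponentially in $x$.

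Thus for $\im\lam\ge0$, $\lam\ne\lam_0$, the equation $-f_{xx}+qf=\lam f$ has a Jost solution
\[
f\sim\exp\big(i\sqrt{\lam-\lam_0}\,(x+(4\lam+2\lam_0)t)\big),\qquad x\to\infty .
\]
By the KdV equation, $f_t-(2q+4\lam)f_x+q_xf$ solves the same equation in $x$. It is $o(|f|)$ at infinity, so it vanishes. Therefore $(f,f_x)|_{x=0}$ is the solution of \eqref{lax} that defines $m$. Finally, \eqref{asym} is the classical high-energy expansion of $w=f_x/f$. Its coefficients are read off from $w_x+w^2=q-\lam$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{P-pos}]
By \eqref{lax},
\[
(\bar\psi\phi)_t=\bar p|\phi|^2+(2g_0^2+2g_0\lam-4\lam^2-g_2)|\psi|^2 .
\]
The imaginary part of this identity is \eqref{J}. The functions $\psi,\phi$ that define $m$ are holomorphic in $\D_L$. For $\lam\in\C_+$ we have $\im(\bar\psi\phi)=\im\lam\int_0^\infty|f|^2dx>0$. For $\re\lam>L$ and $\im\lam\le0$, the quantity $\im(\bar\psi\phi)$ is positive at $t=0$ and nondecreasing by \eqref{J}. In both cases $\psi\ne0$ and $\im m>0$.
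\end{proof}

We record two more identities. First, if $\chi$ is smooth and decays exponentially together with its derivatives, then
\begin{equation}\label{mass}
\frac d{dt}\int_0^\infty\chi q\,dx=\chi(0)(g_2-3g_0^2)-\chi'(0)g_1+\chi''(0)g_0+\int_0^\infty(\chi'''q-3\chi'q^2)\,dx .
\end{equation}
For $h$ that is not smooth, this formula defines $g_1$ and $g_2$ as distributions. Second, \eqref{ric} is equivalent to
\[
\nu_t=-2ipk\nu+2ikg_1-g_2+2g_1\nu-p\nu^2+\frac{ig_0'}{2k}.
\]
For $|z|^2\ge8|g_0|$ we have $2ik=-z+O(|g_0|/|z|)$. Since $p=-z^2+2g_0$, it follows that
\begin{equation}\label{nu}
\nu_t+z^3\nu=-zg_1-g_2+S,
\end{equation}
where
\begin{equation}\label{S}
\Big|S-\frac{g_0'}z\Big|\ls\frac{|g_0g_0'|}{|z|^3}+\frac{|g_0g_1|}{|z|}+(|g_0z|+|g_1|)|\nu|+|z\nu|^2 .
\end{equation}

We shall also use the trace formula of Gesztesy and Simon.

\begin{lem}[\cite{GS}]\label{L-trace}
Let $V$ be continuous and bounded on $\R$, and let $E_0\le\inf\operatorname{spec}(-\partial_x^2+V)$. Let $\mathcal G$ be the Green function of this operator, and set $\xi(x,\lam)=\frac1\pi\arg\mathcal G(x,x;\lam+i0)\in[0,1]$. Then
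\[
V(x)=E_0+\lim_{\alpha\downarrow0}\int_{E_0}^\infty e^{-\alpha\lam}\big(1-2\xi(x,\lam)\big)\,d\lam .
\]
\end{lem}

\section{Uniform bounds}\label{S-bd}

\subsection{A Lyapunov functional}

\begin{proof}[\bf Proof of Proposition \ref{P-diss}]
Here $|g_0|,|g_0'|\le\frac16$. For real $\lam\ge4$, write $m=a+i\rho$ and $\sigma=a_\lam/\rho$. Proposition \ref{P-pos} and the Schwarz--Pick lemma give
\begin{equation}\label{pick}
\rho>0,\qquad |\sigma|\le\frac2{\lam-1}.
\end{equation}

\emph{Step 1: the identity.} By \eqref{ric},
\begin{align*}
\rho_t&=2(g_1-pa)\rho,\\
a_{\lam t}&=-(8\lam-2g_0)-4(a^2-\rho^2)+2(g_1-pa)a_\lam+2p\rho\rho_\lam .
\end{align*}
Since $8\lam-2g_0=4k^2+p$, we obtain
\[
\sigma_t=4\rho+2p\rho_\lam-\frac{4k^2+p+4a^2}\rho .
\]
Using $\partial_\lam(2pk)=8k+p/k$ and $\partial_\lam(2pk^2)=2(4k^2+p)$, this becomes
\begin{equation}\label{vir}
k\sigma_t=\partial_\lam\big[2pk(\rho-k)\big]-e,\qquad
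e:=\frac{(4k^2+p)(\rho-k)^2+4k^2a^2}{k\rho}.
\end{equation}
Let $D(t)=\int_4^\infty e\,d\lam$, which is finite and continuous by \eqref{asym}. Put $X=|\nu|^2/(k\rho)$. Since $|m+ik|^2\ge4k\rho$,
\begin{equation}\label{coer}
e\ge4k^2X\ge16k^2|r|^2 .
\end{equation}
So it suffices to bound the integral of $D$ over unit time intervals.

\emph{Step 2: coercivity.} We claim that
\begin{equation}\label{Phi1}
\int_4^\infty k|\sigma|\,d\lam\ls D^{1/3}.
\end{equation}
First, $\lam|\sigma|\ls|r|+\lam|r_\lam|$. If $|r|\ge\frac12$, this follows from \eqref{pick}. If $|r|\le\frac12$, it follows from $\rho\ge k/3$ and $a=\re\frac{2ikr}{1-r}$.

Next, on $\{\re\lam>1\}$ we have $|m+ik|\ge\re k\ge|k|/\sqrt2$. So $r$ is holomorphic there and $|r|\le4$. For $K=2,4,8,\dots$, the function $r_K(\zeta)=r(K^2\zeta)$ is therefore bounded in $H^5(1,4)$, uniformly in $K$. By \eqref{coer}, $\|r_K\|_{L^2(1,4)}^2\ls K^{-4}D$. Interpolation gives
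\[
\|r_K\|_{C^1[1,4]}\ls\|r_K\|_{H^{5/3}(1,4)}\ls(K^{-4}D)^{1/3}.
\]
Hence $\int_{K^2}^{4K^2}k|\sigma|\,d\lam\ls K^{-1/3}D^{1/3}$. Summing over $K$ proves \eqref{Phi1}.

\emph{Step 3: cancellation of the unknown traces.} For a small absolute constant $c>0$, define
\[
\Phi_1=\int_4^\infty k\sigma\,d\lam,\qquad \Phi_2=\frac12\int_4^5\log\rho\,d\lam,\qquad \Phi_3=\int_0^\infty e^{-cx}q\,dx .
\]
By \eqref{asym}, $2pk(\rho-k)\to g_2$ as $\lam\to\infty$, locally uniformly in $t$. We integrate \eqref{vir} over $[4,\Lambda]$ and let $\Lambda\to\infty$. With \eqref{pick}, this shows that $\Phi_1\in C^1$ and
\[
\Phi_1'=g_2-D-2pk(\rho-k)\big|_{\lam=4}-\frac{g_0'}2\int_4^\infty\frac\sigma k\,d\lam\ \le\ g_2-D+C .
\]
We have $\rho/k+k/\rho\le2+X$ and $a^2\le k\rho X$. On $[4,5]$ these give $|a|\ls1+X$ and $|\log\rho|\ls1+X^{1/2}$. Thus
\[
\Phi_2^2\ls1+D,\qquad \Phi_2'=g_1-\int_4^5pa\,d\lam\le g_1+C_1(1+D).
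\]
Fix $c\in(0,1)$ with $cC_1\le\frac12$. By \eqref{mass} and the Cauchy--Schwarz inequality,
\[
\Phi_3'\ge g_2+cg_1+3c^2\Phi_3^2-c^3\Phi_3-C\ge g_2+cg_1+2c^2\Phi_3^2-C .
\]
In the derivative of $\Phi=\Phi_1+c\Phi_2-\Phi_3$, both $g_1$ and $g_2$ cancel. Also $\Phi^2\ls1+D+\Phi_3^2$ by \eqref{Phi1}. Therefore, for absolute constants $c_2,C_2>0$,
\begin{equation}\label{lyap}
\Phi'\le-\tfrac12D-2c^2\Phi_3^2+C\le-\tfrac14D-c_2\Phi^2+C_2 .
\end{equation}
Since $|\Phi(0)|\ls1$, this bounds $\Phi$ from above. If $\Phi$ ever fell below $-2\sqrt{C_2/c_2}$, then \eqref{lyap} would drive it to $-\infty$ in finite time. This is impossible, because $\Phi$ is finite for all $t$. So $|\Phi|\ls1$, and integrating \eqref{lyap} over a unit interval completes the proof.
\end{proof}

\subsection{Regularity of the boundary values}

\begin{proof}[\bf Proof of Proposition \ref{P-reg}]
Suppose first that $\arg z\in[-\frac\pi9,0]$ or $\arg z=-\frac{2\pi}3$. Then $\re z^3\ge\frac12|z|^3$. For large $|z|$, \eqref{nu} and \eqref{S} give
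\[
\partial_t|\nu|\le-\tfrac12|z|^3|\nu|+2|z|+C\big(|z\nu|+|z\nu|^2\big).
\]
Since $\nu=0$ initially, it follows that $\nu$ stays finite and $|\nu|\le5|z|^{-2}$ for $t\le t_1$, provided $|z|\ge R$ with $R$ large.

Now consider an arc $|z|=\varrho\ge R$, $-\frac{2\pi}3\le\arg z\le-\frac\pi9$. Its image in the $\lam$-plane has length $O(\varrho^2)$ and lies at distance $\gtrsim\varrho^2$ from the complement of $\D_1$. At the end $\arg z=-\frac{2\pi}3$, the value of $m/\varrho$ is close to $\frac12e^{i\pi/3}$. By the Schwarz--Pick lemma, $|m|\ls\varrho$ on the whole arc.

Thus $z^2\nu$ is holomorphic on $\Omega_R$, grows at most polynomially, and is bounded by an absolute constant on $\Gamma=\partial\Omega_R$. The Phragm\'en--Lindel\"of principle gives $|\nu|\ls|z|^{-2}$ on $\Omega_R$. In particular $|S|\ls|z|^{-1}$ there.

Let $\eta$ be a smooth cutoff with $\eta=0$ for $t\le t_1-2$ and $\eta=1$ for $t\ge t_1-1$. By \eqref{nu},
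\begin{equation}\label{duh}
\eta\nu=-\int_{-\infty}^te^{-z^3(t-s)}\eta\,(zg_1+g_2)\,ds+w,\qquad
w=\int_{-\infty}^te^{-z^3(t-s)}(\eta S+\eta'\nu)\,ds .
\end{equation}
For $z\in\Gamma$ and $t\le t_1$ we have $|w|\ls|z|^{-4}$ and $|w_t|\ls|z|^{-1}$. Hence $\|w(\cdot,z)\|_{C^{5/6}}\ls|z|^{-3/2}$, which is integrable on $\Gamma$.

We integrate \eqref{duh} over $\Gamma$. The left side gives zero by Cauchy's theorem. Deforming $\Gamma$ into two rays from the origin, we find for $j=0,1$ and $\tau>0$ that
\[
\int_\Gamma z^je^{-z^3\tau}dz=b_j\big(1-e^{-2\pi i(j+1)/3}\big)\tau^{-(j+1)/3},\qquad b_j\in\R\setminus\{0\}.
\]
The two complex factors are linearly independent over $\R$, and $g_1,g_2$ are real. So each of the Abel integrals
\[
\int_{-\infty}^t(t-s)^{-2/3}\eta g_1\,ds,\qquad \int_{-\infty}^t(t-s)^{-1/3}\eta g_2\,ds
\]
is bounded in $C^{5/6}(-\infty,t_1]$. Both vanish for $t\le t_1-2$. On such functions, the Riemann--Liouville derivative of order $\alpha\in(0,\frac56)$ is bounded from $C^{5/6}$ to $C^{5/6-\alpha}$ \cite{HL}. Taking $\alpha=\frac13$ and $\alpha=\frac23$, we conclude that $\eta g_1$ is bounded in $C^{1/2}$ and $\eta g_2$ is bounded in $C^{1/6}$.
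\end{proof}

\subsection{From the boundary to the quarter plane}

\begin{proof}[\bf Proof of Theorem \ref{T-bound}]
\emph{Step 1: the traces.} We claim that $B(t)=\max\{|g_1|^{1/3},|g_2|^{1/4}\}$ is bounded by an absolute constant when $h$ is smooth and $M\le1$.

If not, then for each integer $j\ge1$ there is such a solution for which $B$ reaches the value $j$. Apply \eqref{scale} with $s=1/j$, and move the first time at which this happens to $t=0$. The rescaled solutions satisfy
\[
M\le j^{-2},\qquad B\le1\ \text{ on }(-\infty,0],\qquad B(0)=1 .
\]
By Proposition \ref{P-reg}, along a subsequence $(g_1,g_2)$ converges uniformly on $[-1,0]$ to a pair $(\tilde g_1,\tilde g_2)$ that does not vanish at $t=0$.

The scaling replaces $r(t,\lam)$ by $r(j^{-3}t,j^2\lam)$. So Proposition \ref{P-diss} gives, for the rescaled solutions,
\[
\int_{-1}^0\int_{R^2}^{2R^2}|r|^2\,d\lam\,dt\ls j^{-1}.
\]
On this rectangle $m$ is uniformly bounded, and hence $\nu\to0$ in $L^2$. By \eqref{S}, $S\to0$ in $L^1$. Passing to the limit in \eqref{nu} in the sense of distributions gives $z\tilde g_1+\tilde g_2=0$. Here $z$ is imaginary, so $\tilde g_1=\tilde g_2=0$. This contradiction proves the claim.

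By scaling, and by Proposition \ref{P-reg} again, every smooth $h$ satisfies
\begin{equation}\label{all}
|g_1|\ls M^{3/2},\qquad |g_2|\ls M^2,\qquad |\nu|\ls M^{3/2}|z|^{-2}\quad\text{on }\Omega_{C\sqrt M},
\end{equation}
for all $t$. Moreover, $g_1$ and $g_2$ are bounded in $C^{1/6}(\R)$ in terms of $M$.

\emph{Step 2: the interior.} Let $h$ be smooth, normalize $M=1$, and fix $t$. Let $V=q(\cdot,t)$ on $\R^+$ and $V=g_0(t)$ on $\R^-$. Let $f_\pm$ be the Jost solutions for $V$ at $\pm\infty$, and put $m_\pm=f_\pm'/f_\pm$. At $x=0$ we have $m_+=m$ and $m_-=-ik$.

By \eqref{all}, there is an absolute constant $\Lambda\ge1$ such that, for $\lam\le-\Lambda$, $m$ is finite and negative while $-ik>0$. So these $\lam$ are not eigenvalues, and $-\partial_x^2+V\ge-\Lambda$.

For $\lam\ge\Lambda$, the quotient
\[
\frac{|m_+-\overline{m_-}|}{|m_+-m_-|}=\frac{|W(f_+,\overline{f_-})|}{|W(f_+,f_-)|}
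\]
of Wronskians does not depend on $x$. At $x=0$ it equals $|r|$, which is $O(\lam^{-3/2})$ by \eqref{all}. We have $\mathcal G(x,x)=1/(m_--m_+)$ and $\re(m_+-m_-)=\re(m_+-\overline{m_-})$. Therefore
\[
|1-2\xi(x,\lam)|\le|\cos\pi\xi(x,\lam)|\le|r|\ls\lam^{-3/2}.
\]
Lemma \ref{L-trace} with $E_0=-\Lambda$ now gives $|V(x)|\le3\Lambda+C$ for all $x$.

\emph{Step 3: general signals.} Shift an admissible $h$ slightly to the right and mollify it. This produces smooth signals that converge to $h$ in $H^1_{loc}$, without increasing $\|h\|_\infty$ or $\|h'\|_\infty$. The corresponding solutions converge uniformly on $\R^+\times[0,T]$ for each $T$. By Step 1 and \eqref{mass}, their traces converge locally uniformly to those of $u$. All the stated bounds pass to the limit.
\end{proof}

The solutions of \eqref{lax} also converge in Step 3. Hence Proposition \ref{P-pos} and \eqref{all} hold for every admissible $h$.

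\section{Periodic limit states}\label{S-lim}

In this section we assume the hypotheses of Theorem \ref{T-gen}, with $\eps_0$ small. We also assume, for contradiction, that
\begin{equation}\label{hyp}
(g_1,g_2)\ \text{is eventually $2\pi$-periodic.}
\end{equation}
Since $M\ls\eps^{2/5}$, \eqref{all} gives
\begin{equation}\label{small}
|g_0|,|g_0'|\le\eps,\qquad |g_1|\ls\eps^{3/5},\qquad |g_2|\ls\eps^{4/5},\qquad
|\nu|\ls\eps^{3/5}|z|^{-2}\ \text{ on }\Omega_{C\eps^{1/5}} .
\end{equation}
We write $\av f$ for the mean of $f$ over $[0,2\pi]$. Let $t_0\ge0$ be a zero of the mean-zero primitive of $h_{per}-h_0$, and set $t_n=t_0+2\pi n$.

By \eqref{small} and the Schwarz--Pick lemma, $m(t,\cdot)$ maps each compact subset of $\D_\eps$ into a compact subset of $\C_+$ that does not depend on $t$. Together with \eqref{ric} and Theorem \ref{T-bound}, this shows that the translates $(g_0,g_1,g_2,m)(t_n+\cdot)$ are precompact for locally uniform convergence. We call their limit points $(G_0,G_1,G_2,m_\infty)$ \emph{limit states}. Limit states satisfy \eqref{ric}, \eqref{nu}, \eqref{S} and \eqref{small} for all $t\in\R$. We keep the letters $p,k,\nu,J$ for the quantities built from them.

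By \eqref{hyp}, the $G_j$ are $2\pi$-periodic. So is $m_\infty$. Indeed, for large real $z$ the difference $d(t)=m_\infty(t+2\pi)-m_\infty(t)$ is bounded on $\R$ and satisfies $d_t=(-z^3+O(z))d$. Hence $d=0$ for such $z$, and then for all $\lam$ by analyticity. Define the Floquet exponent
\[
\kappa(\lam)=\av{pm_\infty-G_1},\qquad \lam\in\D_\eps .
\]
Consider \eqref{lax} with coefficients $G_j$. A solution with $\phi=m_\infty\psi$ is multiplied by $e^{2\pi\kappa}$ after one period. Thus $2\cosh2\pi\kappa$ equals the trace $\Delta(\lam)$ of the monodromy matrix, which is entire and real on $\R$.

\begin{pro}\label{P-floq}
There is $E_*<2\lam_0$ such that every limit state satisfies
\[
\kappa(\lam)=i(4\lam+2E)\sqrt{\lam-E}\qquad\text{for some }E\in[-2\eps,E_*].
\]
\end{pro}

The proof uses two lemmas. Put $\gamma=(\beta+h_*)/6$. By \eqref{super}, $\eps^2\ls\gamma\ls\eps$.

\begin{lem}\label{L-cubic}
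For every limit state, $\kappa\sim4i\lam^{3/2}$ at infinity and
\[
\kappa^2=-16(\lam-E_1)(\lam-E_2)(\lam-E_3),
\]
where $E_1\le E_2\le E_3\le\eps$ and $E_1+E_2+E_3=0$. Moreover, $\av{G_2}=O(\eps^2)$.
\end{lem}

\begin{lem}\label{L-form}
For every limit state there is a real number $b=O(\eps)$ with the following property. If $0\le\lam\le\eps$ and $(\psi,\phi)$ solves \eqref{lax} with coefficients $G_j$, then
\[
\av J\ge(1-C\eps^{1/5})\Big(4|\phi(0)+b\psi(0)|^2+(8\lam+2\gamma)|\psi(0)|^2\Big).
\]
\end{lem}

We deduce the proposition first and prove the lemmas afterwards.

\begin{proof}[\bf Proof of Proposition \ref{P-floq}]
\emph{Step 1: there are no gaps in $(0,\eps]$.} Fix $\mu\in(0,\eps]$. By Lemma \ref{L-form} and compactness, there are $n_0$ and a disc $U$ centered at $\mu$ such that
\[
\int_{t_n}^{t_{n+1}}J\,dt\ge0\qquad(n\ge n_0,\ \lam\in U)
\]
for every solution of the original system \eqref{lax}. Since $\mu>\lam_0$, \eqref{J} gives $\im m(t_{n_0},\mu)>0$. After shrinking $U$, the function $m(t_{n_0},\cdot)$ maps $U$ holomorphically into $\C_+$.

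The same is then true of $m(t_n,\cdot)$ for every $n\ge n_0$. This follows from \eqref{J} on the closed lower half of $U$, and from Proposition \ref{P-pos} on the upper half. By Montel's theorem, $m_\infty(0,\cdot)$ extends to a holomorphic map from $U$ into $\C_+$.

Now let $\lam\in U\cap\C_+$. Take the solution of the limit system with $\phi=m_\infty\psi$, normalized by $\im(\bar\psi\phi)(0)=1$. Integrating \eqref{J} over one period gives
\[
e^{4\pi\re\kappa}-1=-2\pi(\im\lam)\av J .
\]
Letting $\im\lam\to0$, we get $\re\kappa=0$ on $U\cap\R$. So $\kappa$ extends across $U\cap\R$ by reflection. Dividing by $\im\lam$ before taking the limit, we get $\im\kappa'=\frac12\av J$ there.

The normalization implies $|\psi(0)|\,|\phi(0)+b\psi(0)|\ge1$. By Lemma \ref{L-form} and the arithmetic-geometric mean inequality,
\begin{equation}\label{group}
\kappa^2\le0,\qquad \im\kappa'\ge2(1-C\eps^{1/5})\sqrt{8\lam+2\gamma}\qquad\text{for }0<\lam\le\eps .
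\end{equation}

\emph{Step 2: the roots.} If $E_3=0$, all three roots vanish. If $E_3>0$, then $E_3$ is a double root, since otherwise $\kappa^2>0$ just to its left. In either case $E_2=E_3=-E/2$, where $E=E_1\in[-2\eps,0]$. This gives the stated form of $\kappa$, and
\begin{equation}\label{kprime}
\im\kappa'(\lam)=\frac{6\lam-3E}{\sqrt{\lam-E}},\qquad\lam>E .
\end{equation}
Letting $\lam\downarrow0$ in \eqref{group} shows that $E\ne0$. At $\lam=|E|/2$, \eqref{group} and \eqref{kprime} give
\[
6|E|\ge(1-C\eps^{1/5})^2(4|E|+2\gamma).
\]
Hence $E\le E_*:=-(1-C'\eps^{1/5})\gamma$. By \eqref{super}, $\gamma>(2+\theta)|\lam_0|$. So $E_*<2\lam_0$ if $\eps_0$ is small.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{L-cubic}]
Let $c>0$ be a small absolute constant, and let $\eps$ be small compared with $c$. For $|\lam|\le c$ the coefficients of \eqref{lax} are small, so $\Delta$ is close to $2$. The entire function $w\mapsto2\cosh(2\pi\sqrt w)$ is invertible near $w=0$. Hence there is a small holomorphic function $w(\lam)$ on this disc, real on $\R$, with $2\cosh(2\pi\sqrt w)=\Delta$. By \eqref{small}, $\kappa$ is small on $\C_+\cap\{c/2<|\lam|<c\}$. So $\kappa^2=w$ there, and therefore on the whole upper half disc.

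On $(-\infty,-c/2)$ the functions $m(t,\cdot)$ are real. By \eqref{small} and reflection, they are holomorphic near this interval and locally bounded uniformly in $t$. So $\kappa$ extends across it and is real on it. On $(\eps,\infty)$ we have $\re\kappa=0$, because
\[
\partial_t\log\im m_\infty=-2\re(pm_\infty-G_1)
\]
and $m_\infty$ is periodic. By reflection, $\kappa^2$ is an entire function that is real on $\R$.

Averaging \eqref{nu} gives $z^3\av\nu=-z\av{G_1}-\av{G_2}+O(|z|^{-1})$ at infinity. Also $ipk=\frac12z^3-3G_0^2/z+O(|z|^{-3})$. Hence
\[
\kappa=\tfrac12z^3+\frac{\av{G_2-3G_0^2}}z+O(|z|^{-2}).
\]
By Liouville's theorem,
\[
\kappa^2=-16\lam^3-4\av{G_2-3G_0^2}\lam+\text{const}.
\]
A nonreal zero of a real cubic is simple, while $\kappa$ is holomorphic in $\C_+$. So all three zeros are real, and their sum is zero.

For $\lam>\eps$ we have $\im\kappa=\av{p\im m_\infty}>0$. Thus $E_3\le\eps$ and $|E_j|\le2\eps$. Comparing the coefficients of $\lam$ gives $\av{G_2}=O(\eps^2)$.
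\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{L-form}]
\emph{Step 1: the oscillating parts of $G_1$ and $G_2$.} Let $G_{j,n}$ and $\nu_n$ denote Fourier coefficients in $t$. By \eqref{nu}, \eqref{S} and \eqref{small},
\[
(z^3+in)\nu_n=-zG_{1,n}-G_{2,n}+\frac{in}zG_{0,n}+O(\eps^{6/5}|z|^{-1}),\qquad z\in\Omega_1 .
\]
For $n\ge1$, evaluate this at $z=n^{1/3}e^{-i\pi/6}$. Also evaluate the relation with index $-n$ at $z=-in^{1/3}$, and take its complex conjugate. Both left sides vanish, so
\[
z^2G_{0,n}+zG_{1,n}+G_{2,n}=O(\eps^{6/5}n^{-1/3})\qquad\text{for }z=n^{1/3}e^{-i\pi/6}\text{ and }z=in^{1/3}.
\]
Let $\zeta_n=n^{1/3}e^{-5\pi i/6}$ be the third root of $z^3+in$. Solving the two equations gives
\[
G_{1,n}=\zeta_nG_{0,n}+O(\eps^{6/5}n^{-2/3}),\qquad G_{2,n}=\zeta_n^2G_{0,n}+O(\eps^{6/5}n^{-1/3}).
\]
Let $F_j$ be the mean-zero primitive of $G_j-\av{G_j}$, and put $N=\sum_{n\ne0}|n|^{-2/3}|G_{0,n}|^2$. Using $|G_{0,n}|\le\eps/|n|$ and Parseval's identity, we obtain
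\begin{equation}\label{means}
|F_0|+|F_2|\ls\eps,\qquad \av{F_2^2}=N+O(\eps^{11/5}),\qquad \av{F_0G_1}=\tfrac12N+O(\eps^{11/5}).
\end{equation}
The definition of $h_*$ says that $\gamma=N-\av{G_0}$. In particular $|\av{G_0}|\ls\gamma$. By the choice of $t_0$, $F_0(0)=F_0(2\pi)=0$.

\emph{Step 2: averaging.} Put $\varphi=\phi+F_2\psi$ and $b=F_2(0)$. For $0\le\lam\le\eps$ we have $p=O(\eps)$. Since $\av{G_2}=O(\eps^2)$, \eqref{lax} and \eqref{small} give
\[
|\psi_t|\ls\eps^{3/5}|\psi|+\eps|\varphi|,\qquad |\varphi_t|\ls\eps^{3/5}(\eps|\psi|+|\varphi|).
\]
Let $\psi_0,\varphi_0$ be the values at $t=0$, and set $Q=|\varphi_0|^2+(\lam+\gamma)|\psi_0|^2$. Then $\eps|\psi_0|\ls Q^{1/2}$. By Gronwall's inequality, on $[0,2\pi]$,
\[
\phi=\varphi_0-F_2\psi_0+O(\eps^{3/5}Q^{1/2}),\qquad
|\psi|^2=|\psi_0|^2+O\big(\eps^{3/5}(|\psi_0|^2+|\varphi_0|^2)\big).
\]
We now use \eqref{means}, and integrate by parts in the third line:
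\begin{align*}
4\av{|\phi|^2}&=4|\varphi_0|^2+4N|\psi_0|^2+O(\eps^{1/5}Q),\\
(8\lam-2\av{G_0})\av{|\psi|^2}&=(8\lam-2\av{G_0})|\psi_0|^2+O(\eps^{3/5}Q),\\
-2\av{F_0'|\psi|^2}&=4\av{F_0\big(p\re(\bar\psi\phi)-G_1|\psi|^2\big)}=-2N|\psi_0|^2+O(\eps^{1/5}Q).
\end{align*}
Adding these gives $\av J=4|\varphi_0|^2+(8\lam+2\gamma)|\psi_0|^2+O(\eps^{1/5}Q)$, which proves the lemma.
\end{proof}

\section{Failure of eventual periodicity}\label{S-fail}

\begin{proof}[\bf Proof of Theorem \ref{T-gen}]
\emph{Step 1: a monotone angle.} For real $\lam<\lam_0$, the solution $(\psi,\phi)$ that defines $m$ is real and never zero. Let $\vartheta(t,\lam)$ be a continuous argument of $\psi+i\phi$ on $[0,\infty)\times(-\infty,\lam_0)$. Then $\tan\vartheta=m$. The function $m(t,\cdot)$ is meromorphic near $(-\infty,\lam_0)$, real on it, and maps $\C_+$ into $\C_+$. It therefore increases between its poles, and
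\begin{equation}\label{mono}
\vartheta(t,\lam_1)\le\vartheta(t,\lam_2)\qquad\text{for all }t\ge0\text{ and }\lam_1<\lam_2<\lam_0 .
\end{equation}

\emph{Step 2: rotation in a limit state.} Assume \eqref{hyp}. By Proposition \ref{P-floq} we can fix $\lam_1<\lam_2$ in $(E_*/2,\lam_0)$. By \eqref{kprime}, there is $c_*>0$ such that every limit state satisfies
\begin{equation}\label{gap}
\im\kappa(\lam_2)-\im\kappa(\lam_1)\ge c_* .
\end{equation}
At $\lam=\lam_1$ and $\lam=\lam_2$, the exponent $\kappa$ is small, nonzero and imaginary. So the real monodromy matrix has two distinct nonreal eigenvalues. Its eigenvector $(1,m_\infty)$ therefore extends continuously from $\C_+$ to these points, with $\im m_\infty>0$. For the corresponding solution $(\psi_*,m_\infty\psi_*)$, the argument of $\psi_*$ increases by $2\pi\im\kappa$ in each period.

Let $(y_1,y_2)$ be any nonzero real solution of the same system, with continuous polar angle $\alpha$. The Wronskian $\psi_*(y_2-m_\infty y_1)$ is constant, because \eqref{lax} is trace free. For each $w\in\C_+$, the map $\alpha\mapsto\arg(\sin\alpha-w\cos\alpha)$ is increasing and sends $\frac\pi2+j\pi$ to $j\pi$. So it differs from $\alpha-\frac\pi2$ by less than $\pi$. Consequently
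\begin{equation}\label{rot}
|\alpha(2\pi\ell)-\alpha(0)+2\pi\ell\,\im\kappa|\le2\pi\qquad\text{for every }\ell\in\mathbb N .
\end{equation}

\emph{Step 3: the contradiction.} Fix $\ell$ with $2\pi\ell c_*\ge4\pi+2$, and let $d_n=\vartheta(t_n,\lam_2)-\vartheta(t_n,\lam_1)$. Every sequence $n\to\infty$ has a subsequence along which the translates converge to a limit state and both angles $\vartheta(t_n,\lam_j)$ converge modulo $2\pi$. Continuous dependence for \eqref{lax}, together with \eqref{gap} and \eqref{rot}, gives
\[
\limsup_{n\to\infty}\,(d_{n+\ell}-d_n)\le-2\pi\ell c_*+4\pi\le-2 .
\]
Hence $d_n\to-\infty$, which contradicts \eqref{mono}. So \eqref{hyp} is false, and the first assertion is proved.

\emph{Step 4: interior points.} Suppose that $u(x,\cdot)$ is eventually $2\pi$-periodic for almost every $x\in(0,\delta)$. Take $\chi\in C_c^\infty([0,\delta))$ and $\eta\in C_c^\infty(\R)$. Subtract \eqref{mass} from its translate by $2\pi$, and test the result against $\eta(t-s)$. By Theorem \ref{T-bound} and dominated convergence, all the interior terms tend to zero as $s\to\infty$. So do the terms containing $g_0$. Since $\chi(0)$ and $\chi'(0)$ are arbitrary,
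\[
\lim_{s\to\infty}\int\eta(t-s)\big(g_j(t+2\pi)-g_j(t)\big)\,dt=0,\qquad j=1,2 .
\]
The functions $g_1$ and $g_2$ are uniformly continuous, so this implies \eqref{hyp}. That has been ruled out, and the proof is complete.
\end{proof}

\end{document}
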